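# KSBA stability is automatic in codimension ≥ 3

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All schemes are Noetherian and defined over a field of characteristic 0. The moduli theory of pairs $(X,\Delta=\sum_{i=1}^s a_iD_i)$ with arbitrary real coefficients $a_i\in(0,1]$ is based on *KSBA stability* [Kol23, Sec. 8.2]. Let $\Lambda$ be the set of integer points in the smallest rational subspace of $\mathbb R^{s+1}$ that contains $(1,a_1,\dots,a_s)$. Besides projectivity, ampleness and K-flatness of the $D_i$, one asks two things of a family $g:(X,\Delta)\to B$.

- $g$ is flat and its fibers are semi-log-canonical (slc).
- $\omega_{X/B}^{[m_0]}\bigl(\sum m_iD_i-\sum_{j\in J}D_j\bigr)$ is flat over $B$ and commutes with base change, for all $(m_0,\dots,m_s)\in\Lambda$ and $J\subset\{j:a_j=1\}$.

We call $g$ *locally KSBA stable* if these hold.

Kollár and Kovács proved that, for the standard coefficients $\frac12,\frac23,\dots,1$, local stability needs to be checked only in codimension $\le2$ [KK23, Thm. 1.2]. They raised the case of arbitrary coefficients in [KK23, Sec. 5]. We settle it here.

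**Theorem 1.1.** *Let $g:(X,\Delta)\to B$ be flat, of finite type and of pure relative dimension, with slc fibers. Let $Z\subset X$ be closed and of codimension $\ge3$ in every fiber. If $g$ is locally KSBA stable on $X\setminus Z$, then it is locally KSBA stable.*

K-flatness can be tested on general hyperplane sections [Kol19, Thm. 6]. So all the local conditions on a KSBA stable family with given fibers are determined in codimension 2.

Over reduced bases, results of this type follow from Lefschetz theorems for local Picard groups; see [Kol13b, BdJ14] and [Kol23, 5.6]. The case where the sheaves have depth $\ge3$ on the fibers is covered by [Kol23, 10.73]. For general coefficients over a non-reduced base, [KK23, Prop. 5.1] treats the sheaves $\omega_{X/B}(D)$ with $0\le D\le\Delta$ integral.

As in [KK23], the full statement does not assume that $g$ is flat along $Z$. The terminology is explained in (1.7).

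**Theorem 1.2.** *Let $g:X\to B$ be of finite type and of pure relative dimension. Let $\Delta=\sum a_iD_i$, where the $D_i$ are effective relative Mumford $\mathbb Z$-divisors and the $a_i\in(0,1]$ are real. Let $Z\subset X$ be closed and $U:=X\setminus Z$. Assume that*

- (1.2.1) *$\operatorname{codim}(Z_b\subset X_b)\ge3$ for every $b\in B$,*
- (1.2.2) *$U\to B$ is flat with slc fibers $(U_b,\Delta|_{U_b})$,*
- (1.2.3) *$K_{U/B}+\Delta|_U$ is $\mathbb R$-Cartier,*
- (1.2.4) *$\operatorname{depth}_ZX\ge2$, and*
- (1.2.5) *the normalization $(\bar X_b,\bar C_b+\bar\Delta_b)$ of every fiber is log canonical, where $\bar C_b$ is the conductor.*

*Then*

- (1.2.6) *$g$ is flat with slc fibers,*
- (1.2.7) *$K_{X/B}+\Delta$ is $\mathbb R$-Cartier, and*
- (1.2.8) *if $F$ is a divisorial sheaf such that $F+\sum\theta_iD_i$ is $\mathbb R$-Cartier on $X$ for some $0\le\theta_i\le a_i$, and $F|_U$ is flat over $B$ and commutes with base change, then the same holds for $F$.*

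The theorem of [KK23] also controls the rounded pluricanonical sheaves in every degree. This part extends to the set
$$\mathcal S:=\{\tfrac12,\tfrac23,\tfrac34,\tfrac45\}\cup[\tfrac56,1],$$
and to no larger one.

**Theorem 1.3.** *In the setting of Theorem 1.2, put $F_m:=\omega_{X/B}^{[m]}\bigl(\sum\lfloor ma_i\rfloor D_i\bigr)$ for $m\in\mathbb Z$.*

- (1.3.1) *Assume that every $a_i$ is in $\mathcal S$. If $F_m|_U$ is flat over $B$ and commutes with base change, then the same holds for $F_m$.*
- (1.3.2) *For every $a\in(0,1)\setminus\mathcal S$ there is a family $(X,aD_1+bD_2)$ over $\mathbb C[\varepsilon]/(\varepsilon^2)$, with $b\in\mathcal S$ and satisfying (1.2.1–5), such that every $F_m|_U$ is invertible but some $F_m$ is not flat.*

For (1.3.1) we need the following property of a single slc pair.

**Theorem 1.4.** *Let $(X,\Delta)$ be an slc pair with coefficients in $\mathcal S$. Let $m\in\mathbb Z$, and let $0\le D\le\lfloor\Delta\rfloor$ be a $\mathbb Z$-divisor. Let $x\in X$ have codimension $\ge3$. Assume that $x$ is not the generic point of an lc center, or that $x$ lies on a component of $\Delta$ whose coefficient $a$ satisfies $\frac56<a<1$ and $ma\notin\mathbb Z$. Then*
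$$\operatorname{depth}_x\,\omega_X^{[m]}\bigl(\lfloor m\Delta\rfloor-D\bigr)\ge3 .$$

**Remarks 1.5.**

(1.5.1) For rational $a_i$, condition (1.2.3) holds as soon as all the $F_m|_U$ are flat and commute with base change. Thus Theorem 1.2 and (1.3.1) contain [KK23, Thm. 1.2].

(1.5.2) For standard coefficients, Theorem 1.4 follows from the depth theorem of Alexeev and Kollár [Kol13a, 7.20]. Kollár asked whether its first alternative holds for coefficients in $[\frac23,1]$ [Kol18, Question 9]. The examples for (1.3.2) have klt fibers, so the answer in that range is negative.

(1.5.3) Over a reduced base with normal generic fibers, the $F_m$ are flat whenever all $a_i\ge\frac12$ [Kol18, Thm. 1]. By (1.3.2), the range is smaller over non-reduced bases.

(1.5.4) Two more questions are left open in [KK23]: whether flatness of the $D_i$ is automatic in codimension $\ge3$, and whether a Du Bois hypothesis suffices for flatness of $X$. Both answers are negative; see Examples 6.2 and 6.3.

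**1.6. Method of proof.** We take two ideas from [KK20, KK23]. One is to deduce flatness of a sheaf from a lifting property of the local cohomology of its dual. The other is to correct $K_{U/B}+\Delta$ by a line bundle that is trivial on the closed fiber.

The proof in [KK23] then passes to a cyclic cover that is again slc, and this requires standard coefficients. Our covers need not be slc or Du Bois. In the spirit of [EV92], we use only one eigensheaf of the cover, and only its local cohomology in degree $\dim X-1$. This is done in Sections 2 and 3, which prove Theorems 1.1 and 1.2.

Sections 4 and 5 prove Theorem 1.4 and (1.3.1). The use of the minimal model program there follows [Kol11a, Kol18]. The interval $(\frac56,1)$ is the known gap among log canonical thresholds of surfaces, which is also used in [Kol11a].

**1.7. Notation.** In the setting of Theorem 1.2, an open subset of $U$ is *big* if its complement has codimension $\ge2$ in every fiber. A *divisorial sheaf* is the push-forward to $X$ of a line bundle on a big open set. Divisorial sheaves form a group, written additively, which contains the classes of $K_{X/B}$ and the $D_i$. A real combination of them is $\mathbb R$-Cartier if it is locally $\mathbb R$-linearly trivial.

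For $B'\to B$, define $F_{B'}$ by pulling back the line bundle and then pushing forward. We use the following criterion [Kol23, 9.17].

(1.7.1) *$F$ is flat and commutes with base change if and only if $F_A\to F_k$ is surjective for every $\operatorname{Spec}A\to B$ with $A$ Artinian local and $k$ its residue field. In this case the fibers of $F$ are $S_2$.*

Surjectivity is unaffected by field extensions. So by the Lefschetz principle we may take $A$ to be a finite local $\mathbb C$-algebra.

A *stratum* of an lc pair is an lc center or an irreducible component. The letter $\epsilon$ denotes a sufficiently small positive rational number.

## 2. Du Bois complexes of cyclic covers

**2.1. Du Bois complexes.** Let $Y$ be a scheme of finite type over $\mathbb C$ and $\Sigma$ a closed subscheme. The sequence $I_\Sigma\to\mathcal O_Y\to\mathcal O_\Sigma$ maps functorially to a distinguished triangle
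$$\underline\Omega^0_{Y,\Sigma}\to\underline\Omega^0_Y\to\underline\Omega^0_\Sigma\xrightarrow{+1};$$
see [Kol13a, Chap. 6]. Finite bijective morphisms do not change $\underline\Omega^0_Y$. By the Matlis dual of [MSS17, Lem. 3.2], which extends a theorem of Kovács and Schwede to non-reduced schemes,
$$H^i_y(\mathcal O_Y)\to\mathbb H^i_y(\underline\Omega^0_Y)\quad\text{is surjective for all $i$ and all $y\in Y$.}\tag{2.1.1}$$

**2.2. Eigenfunctions.** Our covers are obtained by adjoining a root $\phi^{1/r}$ of a rational function, with $r\ge2$. An *eigenfunction* is a function on which $\mu_r$ acts by the same character $\chi$ as on $\phi^{1/r}$.

Let $T$ be smooth, $N=\frac1r\operatorname{div}\phi$, and $S$ a reduced divisor such that $S\cup\operatorname{Supp}N$ is snc. Let $T_Y\to T$ be the normalized cover and $S_Y$ the reduced preimage of $S$. The regular eigenfunctions form the sheaf $\mathcal O_T(\lfloor N\rfloor)$. Those that vanish on $S_Y$ form $\mathcal O_T(\lfloor N-\epsilon S\rfloor)$.

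Locally, $(T_Y,S_Y)$ is a finite quotient of an snc pair. Hence $S_Y$ is seminormal and $\underline\Omega^0_{T_Y,S_Y}\simeq I_{S_Y}$.

**Theorem 2.3.** *Let $(X,\Delta)$ be an affine slc pair of dimension $n$ over $\mathbb C$, and let $0\le\Theta\le\Delta$, where both are $\mathbb Q$-divisors. Let $G$ be a Mumford $\mathbb Z$-divisor with $r(G+\Theta)=\operatorname{div}\phi$, and set*
$$Y:=\operatorname{Spec}_X\bigoplus_{j=0}^{r-1}\mathcal O_X(jG)\,\phi^{j/r}.$$
*Then $H_x^{n-1}(\mathcal O_X(G))\to\mathbb H_x^{n-1}(\underline\Omega^0_Y)$ is injective for every closed point $x\in X$.*

Push-forwards by the finite map $Y\to X$ are omitted from the notation. Note that $Y$ is reduced but need not be normal along $\Theta$. Every eigenfunction on $Y$ vanishes over $\operatorname{Supp}\Theta$, since its $r$th power lies in $\mathcal O_X(-r\Theta)$.

*Proof.* For closed $W\subset X$, let $Y_W$ be its reduced preimage. Call a pair of closed subsets $V\supset W$ *good* if
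$$H^{n-1}_x(I_{Y_W\subset Y_V})_\chi\to\mathbb H^{n-1}_x(\underline\Omega^0_{Y_V,Y_W})$$
is injective. By (2.1.1) for $Y_W$ in degree $n-2$ and the four lemma, if $(V,W)$ and $(W,\emptyset)$ are good, then so is $(V,\emptyset)$. It is therefore enough to find $X\supset W\supset W_1$ such that $(X,W)$, $(W,W_1)$ and $(W_1,\emptyset)$ are good.

Move $G$ so that its support contains no component of $\Delta$ or of the conductor. Let $(\bar X,\bar C+\bar\Delta)$ be the normalization. Choose a log resolution $T$ of this pair and of $\operatorname{div}\phi$, on which the birational transform of $\bar C+\lfloor\bar\Delta\rfloor$ is smooth. Let $f:T\to X$ be the induced map, and write
$$K_T+\Delta_T=f^*(K_X+\Delta),\qquad N=\tfrac1r\operatorname{div}_T\phi,\qquad S=\Delta_T^{=1}=T^1+S^1 .$$
Here $T^1$ consists of the non-exceptional components of $S$ that do not lie over $\operatorname{Supp}\Theta$. Put $W=f(S)$ and $W_1=f(S^1)$.

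Every $(n-1)$-dimensional component of $W_1$ lies in $\operatorname{Supp}\Theta$. So $(\mathcal O_{Y_{W_1}})_\chi$ has support of dimension $\le n-2$, and $(W_1,\emptyset)$ is good.

Set $L=\lceil N-\Delta_T\rceil$ and $\Delta_{T^1}=(\Delta_T-T^1)|_{T^1}$, and put
$$L^1:=(L+T^1)|_{T^1}=\lceil N|_{T^1}-\Delta_{T^1}\rceil .$$
Both $T$ and $T^1$ are generically finite over their images in $X$. By Kawamata–Viehweg vanishing, $L$ and $L^1$ have no higher direct images. In particular, we have an exact sequence
$$0\to f_*\mathcal O_T(L)\to f_*\mathcal O_T(L+T^1)\to f_*\mathcal O_{T^1}(L^1)\to0.\tag{2.3.1}$$

Let $\tau$ be the birational involution of $T^1$ that is the gluing involution on the conductor components and the identity on the others. It preserves $\phi$ and the different [Kol13a, Sec. 5.2]. The last sheaf in (2.3.1) consists of the rational functions $u$ such that
$$v(u)+\tfrac1rv(\phi)+A(v)>0$$
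for every divisorial valuation $v$ on $T^1$, where $A(v)$ is the log discrepancy for $\Delta_{T^1}$. Hence $\tau$ acts on this sheaf.

Let $\mathcal G'\subset\mathcal G''\subset\mathcal O_X(G)$ be the sheaves of eigenfunctions that vanish on $Y_W$ and on $Y_{W_1}$, respectively. We make three observations.

- $L\ge\lfloor N-\epsilon S\rfloor$, with equality along $S$.
- The push-forward of $L+T^1$ to $\bar X$ is the pull-back $\bar G$ of $G$. This uses $0\le\Theta\le\Delta$.
- A section of $\mathcal O_{\bar X}(\bar G)$ lies in the $S_2$ sheaf $\mathcal O_X(G)$ exactly when its restriction to the conductor is $\tau$-invariant.

Together they show that $\mathcal G'=f_*\mathcal O_T(L)$, and that $\mathcal G''$ consists of the sections of $f_*\mathcal O_T(L+T^1)$ with $\tau$-invariant restriction to $T^1$. By (2.3.1),
$$\mathcal G''/\mathcal G'=\bigl(f_*\mathcal O_{T^1}(L^1)\bigr)^\tau .$$

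Functoriality and (2.2), followed by projection to the $\chi$-eigensheaf, give maps
$$\mathcal G'\to\underline\Omega^0_{Y,Y_W}\to Rf_*\mathcal O_T(\lfloor N-\epsilon S\rfloor)\to Rf_*\mathcal O_T(L)=\mathcal G'$$
and
$$\mathcal G''/\mathcal G'\to\underline\Omega^0_{Y_W,Y_{W_1}}\to Rf_*\mathcal O_{T^1}(\lfloor N-\epsilon S^1\rfloor|_{T^1})\to f_*\mathcal O_{T^1}(L^1).$$
The first composite is the identity. The second is the inclusion of the $\tau$-invariants, which splits. In both rows the first arrow therefore has a left inverse, so $(X,W)$ and $(W,W_1)$ are good. ∎

## 3. Families over Artinian rings

**3.1. Setting.** Assume (1.2.1–5), with $B=\operatorname{Spec}A$ for a finite local $\mathbb C$-algebra $(A,\mathfrak m)$. Assume also that $X$ is affine of dimension $n$ and that the $a_i$ are rational.

Let $U_0$ be the closed fiber of $U$, let $j:U\hookrightarrow X$ be the inclusion, and put $X_0:=\operatorname{Spec}j_*\mathcal O_{U_0}$. The pair $(X_0,\Delta_0)$ is demi-normal, is slc outside codimension 3, and has lc normalization. It is therefore slc; see [Kol13a, 5.38] and [KK23, 1.3.5]. For a divisorial sheaf $F$ on $X$, let $F_0$ be the induced divisorial sheaf on $X_0$.

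**Proposition 3.2.** *Let $F$ be a divisorial sheaf such that $F|_U$ is flat with $S_2$ fiber. Assume that*
$$K_{X/A}-F+\Theta\sim_{\mathbb Q}0,\qquad\text{where }\Theta=\textstyle\sum\theta_iD_i,\quad\theta_i\in\mathbb Q\cap[0,a_i].$$
*Then $F\to F_0$ is surjective.*

*Proof.* Let $G$ be the divisorial sheaf $K_{X/A}-F$. Choose $r\ge2$ and an isomorphism $G^{[r]}\simeq\mathcal O_X(-r\Theta)\subset\mathcal O_X$. This defines covers
$$Y=\operatorname{Spec}\bigoplus_{j=0}^{r-1}G^{[j]},\qquad Y_0=\operatorname{Spec}\bigoplus_{j=0}^{r-1}G_0^{[j]},$$
and a finite surjection $Y_0\to Y$. Over a big open set $X^\circ$, this map is the inclusion of the reduced subscheme.

The map is bijective. Indeed, two points over $y\in Y$ would disconnect the preimage of $X^\circ$ in the henselization of $Y$ at $y$. Since $\mathcal O_Y$ is a push-forward from $X^\circ$, this would give a nontrivial idempotent in a local ring.

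So $\underline\Omega^0_Y\simeq\underline\Omega^0_{Y_0}$. By (2.1.1), the composite
$$H^{n-1}_x(G)\to H^{n-1}_x(G_0)\to\mathbb H^{n-1}_x(\underline\Omega^0_{Y_0})_\chi$$
is surjective for every closed point $x$. The second map is injective by Theorem 2.3. Hence the first is surjective.

Choose a Noether normalization $R=\mathbb C[t_1,\dots,t_n]\to H^0(X,\mathcal O_X)$, and put $R_A=R\otimes_{\mathbb C}A$. By local duality,
$$\operatorname{Ext}^1_R(G_0,R)\to\operatorname{Ext}^1_R(G,R)\quad\text{is injective.}\tag{3.2.1}$$
Duality for finite maps gives
$$G=\operatorname{Hom}_{R_A}(F,R_A),\qquad F=\operatorname{Hom}_{R_A}(G,R_A),\qquad F_0=\operatorname{Hom}_R(G_0,R).$$
It suffices to check these identities outside codimension 2, since all the modules are $S_2$.

Outside a closed subset of codimension $\ge3$, the module $F$ is locally free over $R_A$. There $G$ is also locally free, and $G\otimes_A\mathbb C=G_0$.

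For a finite $A$-module $M$, put $\Phi^i(M)=\operatorname{Ext}^i_R(G\otimes_AM,R)$. Modules supported in codimension $\ge3$ have $\operatorname{Ext}^i_R(-,R)=0$ for $i\le2$. Hence $\Phi^i(\mathbb C)=\operatorname{Ext}^i_R(G_0,R)$ for $i=0,1$, and every exact sequence $0\to M'\to M\to\mathbb C\to0$ gives an exact sequence
$$\Phi^0(M)\to\Phi^0(M')\to\Phi^1(\mathbb C)\to\Phi^1(M).$$
The quotient map $A\to\mathbb C$ factors through $M$, so the last arrow is injective by (3.2.1). By induction on length, $\Phi^0$ takes injections to surjections.

Apply this to $\mathbb C\hookrightarrow A^\vee:=\operatorname{Hom}_{\mathbb C}(A,\mathbb C)$. Since $\Phi^0(A^\vee)=\operatorname{Hom}_{R_A}(G,R_A)=F$, the resulting surjection is $F\to F_0$. ∎

*Proof of Theorem 1.2.*

**Case I: the setting of (3.1), with rational $\theta_i$.** Shrink $X$ around a given point, and choose $r$ such that $M=r(K_{U/A}+\Delta|_U)$ is a line bundle that is trivial on $U_0$.

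The kernel of $\operatorname{Pic}U\to\operatorname{Pic}U_0$ is a quotient of
$$H^1(U,1+\mathfrak m\mathcal O_U)\simeq H^1(U,\mathfrak m\mathcal O_U),$$
so it is divisible. Write $M\simeq L^r$ with $L|_{U_0}$ trivial. Then $K_{X/A}-j_*L+\Delta\sim_{\mathbb Q}0$.

By Proposition 3.2 with $\Theta=\Delta$, the map $j_*L\to\mathcal O_{X_0}$ is surjective. A lift of $1$ trivializes $L$, so $j_*L\simeq\mathcal O_X$ by (1.2.4). Thus $r(K_{X/A}+\Delta)\sim0$, and $\mathcal O_X\to\mathcal O_{X_0}$ is surjective. With (1.7.1), this proves (1.2.6) and (1.2.7).

For $F$ as in (1.2.8), we now have locally
$$K_{X/A}-F+\textstyle\sum(a_i-\theta_i)D_i\sim_{\mathbb Q}0,$$
so Proposition 3.2 applies again.

**Case II: $B$ Artinian, real coefficients.** The real linear relations among finitely many divisor classes are spanned by rational ones. On a fixed log resolution, being log canonical is a finite system of rational linear inequalities. So the hypotheses persist when we replace $(a_i,\theta_i)$ by a nearby rational point of the smallest rational affine subspace containing it.

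Case I gives (1.2.6) and (1.2.8). The nearby rational vectors $(1,a'_1,\dots,a'_s)$ span $\Lambda\otimes\mathbb Q$. Hence $m_0K_{X/A}+\sum m_iD_i$ is $\mathbb Q$-Cartier for every $(m_i)\in\Lambda$, which is equivalent to (1.2.7).

**Case III: arbitrary $B$.** The hypotheses are inherited by every Artinian base change, once its structure sheaf is replaced by $j_*\mathcal O_{U_A}$. So (1.2.6) and (1.2.8) follow from Case II and (1.7.1).

For (1.2.7), take $(m_i)\in\Lambda$ and let $M$ be a positive multiple of $m_0K_{X/B}+\sum m_iD_i$ that is invertible on $U$. By Case II, every $M_A$ is $\mathbb Q$-Cartier, so (1.2.8) applies to its multiples with $\theta_i=0$. By (1.7.1), all multiples of $M$ are flat and commute with base change. Given $x\in X$, some positive multiple is invertible on the fiber at $x$, and is therefore invertible at $x$. ∎

*Proof of Theorem 1.1.* The sheaves indexed by $\Lambda$ are flat on $X\setminus Z$ and are $\mathbb Q$-Cartier on the fibers. As above, this gives (1.2.3). The other hypotheses of Theorem 1.2 are clear. By (1.2.7), these sheaves are $\mathbb Q$-Cartier on $X$. Now apply (1.2.8) with $\theta_j=1$ for $j\in J$ and $\theta_i=0$ otherwise. ∎

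## 4. Log canonical pairs with coefficients in $\mathcal S$

Fix $m\in\mathbb Z$. An *$\mathcal S$-pair* is a quasi-projective lc pair over $\mathbb C$ with rational coefficients in $\mathcal S$. On any crepant model $(T,\Delta_T)$ of it, put
$$N_T=m(K_T+\Delta_T),\qquad\Theta_T=\{m\Delta_T\},\qquad F_T=\mathcal O_T(\lfloor N_T\rfloor).$$

A *gap divisor* is a prime divisor on some crepant model whose coefficient $a$ satisfies $\frac56<a<1$ and $ma\notin\mathbb Z$. A *gap component* is a gap divisor on the pair itself. Away from the gap components of an $\mathcal S$-pair we have $\Theta\le\Delta$.

**4.1. Known results.** We use the following.

(4.1.1) Let $(X,\Delta)$ be $\mathbb Q$-factorial dlt and projective over $V$, with $K_X+\Delta\sim_{\mathbb Q,V}0$. Let $\Gamma\ge0$ be a $\mathbb Q$-divisor supported on $\Delta$. Then a $(K_X+\Delta-\epsilon\Gamma)$-MMP over $V$ ends either with a Mori fiber space or with a model on which $-\Gamma$ is relatively semiample [Bir12, Thm. 1.1].

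(4.1.2) Let $(T,\Xi)$ be an snc pair with $\Xi$ a boundary, $f:T\to X$ projective, and $L$ a $\mathbb Z$-divisor with $L-K_T-\Xi$ $f$-semiample. Then every associated point of $R^if_*\mathcal O_T(L)$ is the generic point of the image of a stratum of $(T,\Xi)$. This is due to Ambro and Fujino [Fuj11, Thm. 6.3].

(4.1.3) An intersection of lc centers is a union of lc centers, and an lc center is normal away from the smaller ones [Fuj11, Thm. 9.1].

(4.1.4) Let $X^d$ be a dlt model of an lc pair $(X,\Delta)$. The minimal strata of $X^d$ that dominate a given lc center are crepant birational to each other. Their class is the *source* of the center, and it is unchanged by adjunction to a component of $\lfloor\Delta\rfloor$. Let $E$ be a stratum of $X^d$, with Stein factorization $E\to V'\to X$. Then every component of the preimage in $V'$ of a stratum of $X$ is the image of a stratum of $E$. See [Kol11b, Thm. 1 and Cor. 11].

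We also use the following construction.

(4.1.5) Let $f:T\to X$ be a log resolution of an lc pair $(X,\Xi)$ and of a $\mathbb Q$-Cartier divisor $N$. Put
$$N^\sharp=\lceil f^*N-\Xi_T+\epsilon\,\Xi_T^{=1}\rceil\ \ge\ \lfloor f^*N\rfloor .$$
Then $N^\sharp-K_T-f^*(N-K_X-\Xi)$ is an snc boundary whose reduced part is at most $\Xi_T^{=1}$. If $\{N\}\le\Xi$ and $N$ is integral along $\lfloor\Xi\rfloor$, then $f_*\mathcal O_T(N^\sharp)=\mathcal O_X(\lfloor N\rfloor)$.

**Lemma 4.2.** *Let $(X,\Delta)$ be an $\mathcal S$-pair.*

1. *The normalization of a component $S$ of $\lfloor\Delta\rfloor$, with its different, is an $\mathcal S$-pair. If a component with coefficient $a\in(\frac56,1)$ meets $S$ in codimension 2, then the different has coefficient $1-\frac{1-a}{c}$ there, for some integer $c\ge1$. In particular, gap components induce gap components.*
2. *A sum of elements of $\mathcal S$ with a term in $(\frac56,1)$ is never equal to $2$.*
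3. *Let $\Delta^+$ be obtained from $\Delta$ by raising all coefficients in $(\frac56,1)$ to $1$. If $X$ is $\mathbb Q$-factorial and klt, then $(X,\Delta^+)$ is lc in codimension 2.*

*Proof.* (1) The coefficients of the different are $1$, or have the form $1-\frac1c(1-\sum n_ia_i)\le1$. Here the sum is over the other components through the point, and the $n_i$ are positive integers [Kol13a, Sec. 4.1]. Since $a_i\ge\frac12$, the sum is $0$, a single $a_i$, or $\frac12+\frac12$.

(2) The remaining terms would have sum in $(1,\frac76)$. But the smallest sum of elements of $\mathcal S$ that exceeds $1$ is $\frac12+\frac23$.

(3) Cutting by hyperplanes, we may assume that $X$ is a surface. Suppose that the largest $t\le1$ for which $\Delta+t(\Delta^+-\Delta)$ is lc is less than $1$. This boundary has coefficients in $\mathcal S$, and it has an exceptional lc place $E$ centered on $\operatorname{Supp}(\Delta^+-\Delta)$. Extract only $E$. By (1), the different on $E\simeq\mathbb P^1$ has a coefficient in $(\frac56,1)$. Its degree is 2, contradicting (2). ∎

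Note that $\Theta+\lfloor\Delta\rfloor\le\Delta^+$. So under the assumptions of (3), the pair $(X,\Theta)$ is klt at every codimension 2 point that lies on a gap component.

**Lemma 4.3.** *Let $N$ be a $\mathbb Q$-Cartier divisor on a normal variety $X$. Let $f:T\to X$ be a log resolution and $L=\mathcal O_T(\lfloor f^*N\rfloor)$.*

1. *If $\xi\in X$ has codimension $\ge3$, then $H^0_\xi(R^1f_*L)\to H^2_\xi(\mathcal O_X(\lfloor N\rfloor))$ is an isomorphism.*
2. *If $X$ is $\mathbb Q$-factorial and klt, then every associated point of $R^1f_*L$ is a codimension 2 point at which $(X,\{N\})$ is not klt.*

*Proof.* The sheaf $\omega_T\otimes L^{-1}$ has no higher direct images, by Kawamata–Viehweg vanishing. By duality, $\mathbb H^i_\xi(Rf_*L)=0$ for $i<\operatorname{codim}\xi$. For $\operatorname{codim}\xi\ge2$ we get an exact sequence
$$0\to H^0_\xi(R^1f_*L)\to H^2_\xi(\mathcal O_X(\lfloor N\rfloor))\to\mathbb H^2_\xi(Rf_*L).$$
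This gives (1).

In (2), the sheaf $\mathcal O_X(\lfloor N\rfloor)$ is Cohen–Macaulay [KM98, 5.25], so only codimension 2 points can occur. There the last arrow is dual to
$$f_*\mathcal O_T(K_T+\lceil-f^*N\rceil)\to\mathcal O_X(K_X-\lfloor N\rfloor),$$
which is surjective where $(X,\{N\})$ is klt. ∎

**Lemma 4.4.** *Let $X^d$ be a $\mathbb Q$-factorial dlt model of an $\mathcal S$-pair $(X,\Delta)$. Choose divisors $D,\Gamma$ on $X^d$ in one of two ways:*

- (a) *$D=0$, and $\Gamma$ is the part of $\Theta_{X^d}$ supported on the gap components;*
- (b) *$D\le\lfloor\Delta_{X^d}\rfloor$ is reduced, and $\Gamma=\Theta_{X^d}+D$.*

*Let $W\subset X$ be the image of $\operatorname{Supp}\Gamma$. Then there is a birational contraction of $X^d$ to a crepant $\mathcal S$-pair $\pi:(X',\Delta')\to X$, with $X'$ $\mathbb Q$-factorial and klt, such that $\pi^{-1}(W)=\operatorname{Supp}\Gamma'$ and $R^1\pi_*\mathcal O_{X'}(\lfloor N_{X'}\rfloor-D')$ has no associated point in $W$.*

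*Proof.* By (4.1.1) we can make $-\Gamma'$ $\pi$-semiample. The negativity lemma [KM98, 3.39] gives $\pi^{-1}(W)=\operatorname{Supp}\Gamma'$. Put
$$L'=\lfloor N_{X'}\rfloor-D',\qquad\Xi=\Delta'-\Theta_{X'}-D'+(1-\epsilon)\Gamma'.$$
Then $0\le\Xi\le\Delta'-\epsilon\Gamma'$, so no stratum of $(X',\Xi)$ lies over $W$. Moreover,
$$L'-K_{X'}-\Xi\sim_{\mathbb Q,\pi}-(1-\epsilon)\Gamma'$$
is $\pi$-semiample.

Apply (4.1.5) on a log resolution $f':T\to X'$. By the Leray spectral sequence, $R^1\pi_*\mathcal O_{X'}(L')$ embeds in $R^1(\pi f')_*\mathcal O_T(L'^\sharp)$. Now use (4.1.2). ∎

The next lemma moves a gap divisor down to the smallest stratum.

**Lemma 4.5.** *Let $z$ be a closed point on a gap component of an $\mathcal S$-pair $(X,\Delta)$, and let $V$ be the minimal stratum through $z$. Then a dlt model has a stratum $E$ with image $V$, which carries a gap divisor whose image contains $z$. If $V=\{z\}$, then the source of $z$ has a gap divisor.*

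*Proof.* Among the strata of the dlt model that carry a gap divisor $P$ whose image contains $z$, choose $E$ of minimal dimension. Let $E\to V'\to X$ be the Stein factorization, and choose $z'\in V'$ over $z$ in the image of $P$.

We claim that $S=\lfloor\Delta_E\rfloor$ does not meet the fiber over $z'$. Granting this, (4.1.4) shows that $V'$ maps onto $V$. If $V=\{z\}$, then $S=0$, so $E$ is the source.

Suppose that $S$ meets this fiber. Replace $E$ by a small $\mathbb Q$-factorialization, and extract $P$ if it is exceptional [BCHM10, 1.4.3]. The center of $P$ contains no lc center, because discrepancies are integers near the generic point of an lc center of a dlt pair. So $E$ is still a dlt $\mathcal S$-pair.

Run the $(K_E+\Delta_E-\epsilon S)$-MMP over $V'$. At every stage the non-klt locus is $S$, so $S$ continues to meet the fiber over $z'$. At no stage does $P\cap S$ meet this fiber. Otherwise Lemma 4.2(1) would give a gap divisor over a component of $S$, contradicting the minimality of $E$.

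Every contracted curve meets $S$, so it follows that $P$ is never contracted. The program cannot end with $-S$ nef. In that case $S$ would contain the connected fiber over $z'$, and would meet $P$ there.

So it ends with a Mori fiber space on which $S$ is relatively ample. Then $P$ contains no contracted curve over $z'$. Hence $P$ is generically finite over the base, and the general fiber is $\mathbb P^1$. The boundary on this fiber has degree 2 and includes points of $P$. This contradicts Lemma 4.2(2). ∎

**Lemma 4.6.** *Let $(E,\Delta)$ be a projective dlt $\mathcal S$-pair with $K_E+\Delta\sim_{\mathbb Q}0$, whose minimal strata have gap divisors. Then $H^0(T,F_T)=H^1(T,F_T)=0$ for every log resolution $T$ of $E$.*

*Proof.* Let $\tilde E$ be a resolution of the cyclic cover defined by a trivialization of $rN_T$. The two groups are the $\chi$-eigenspaces of $H^i(\tilde E,\mathcal O_{\tilde E})$, so they are crepant birational invariants.

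A nonzero section of $F_T$ forces $m(K_E+\Delta)\sim0$. The same then holds on every stratum, which excludes gap divisors. So $H^0=0$.

For $H^1$ we use induction on $\dim E$. We may assume that $E$ is $\mathbb Q$-factorial. If $S=\lfloor\Delta\rfloor\ne0$, apply (4.1.1) with $\Gamma=S$. If $S=0$, extract a gap divisor $P$ and take $\Gamma=P$. In both cases we reach a Mori fiber space $h:E'\to V$, of relative dimension $d$, on which $\Gamma'$ is relatively ample. When $S=0$, Lemma 4.2(2) gives $d\ge2$.

*First suppose that $d\ge2$ and $\Theta_{E'}$ dominates $V$.* This includes the case $S=0$. The pair $(E',\Theta_{E'})$ is klt in codimension 2. On gap components this follows from Lemma 4.2(3). Elsewhere it holds because $\Theta_{E'}\le\Delta'-\epsilon\Gamma'$, and the latter boundary is klt. So $H^1(T,F_T)=H^1(E',F_{E'})$ by Lemma 4.3(2).

The divisor $\lfloor N_{E'}\rfloor\sim_{\mathbb Q}-\Theta_{E'}$ is $h$-antiample. By Kawamata–Viehweg vanishing, $Rh_*\mathcal O_{E'}(K_{E'}-\lfloor N_{E'}\rfloor)$ is a sheaf. Since $F_{E'}$ is Cohen–Macaulay, duality gives $R^ih_*F_{E'}=0$ for $i<d$. Thus $H^1(E',F_{E'})=0$.

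*Otherwise,* a component $S_1$ of $S$ dominates $V$, and either $\Theta_{E'}$ is vertical or $d=1$. In the first case, the cyclic cover of a general fiber is a cover of a klt Fano variety that is étale in codimension 1. In the second, it is a cover of $\mathbb P^1$ with at most two branch points.

In both cases, the components of the general fiber of $\tilde E\dashrightarrow V$ have irregularity 0. The preimage of $S_1$ meets each of them. Hence this preimage has the same Albanese image as $\tilde E$, component by component. If $\tilde S_1$ is a resolution of the preimage, then $H^1(\tilde E,\mathcal O)\to H^1(\tilde S_1,\mathcal O)$ is therefore injective. The $\chi$-eigenspace of the target vanishes by induction. ∎

**Proposition 4.7.** *Let $x$ be a closed point of an $\mathcal S$-pair $(X,\Delta)$ of dimension $\ge3$. Assume that $x$ is not an lc center, or that its source has a gap divisor. Then $H^2_x(F_X)=0$.*

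*Proof.* By Lemma 4.3(1), we must show that $H^0_x(R^1f_*F_T)=0$ for a log resolution $f:T\to X$.

Suppose that $x$ lies on a gap component. Take $X'$ as in Lemma 4.4(a), and let $T$ dominate it via $f':T\to X'$. Consider the exact sequence
$$0\to R^1\pi_*F_{X'}\to R^1f_*F_T\to\pi_*R^1f'_*F_T .$$
The point $x$ is not associated to the first term. The fiber $\pi^{-1}(x)$ is contained in the gap components, so by Lemmas 4.2(3) and 4.3(2) it contains no associated point of $R^1f'_*F_T$. Hence $x$ is not associated to the last term either.

Otherwise $\Theta\le\Delta$ near $x$. Choose $T$ such that $f^{-1}(x)$ is part of the snc divisor, and let $T_0$ be the sum of the components of $\Delta_T^{=1}$ over $x$. Put $F^\sharp=\mathcal O_T(N_X^\sharp)$, using (4.1.5) with $\Xi=\Delta$.

Since $f_*F^\sharp=F_X$, the isomorphism of Lemma 4.3(1) factors through $H^0_x(R^1f_*F^\sharp)$. By (4.1.2), $x$ is not associated to $R^1f_*F^\sharp(-T_0)$. So both maps in
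$$H^0_x(R^1f_*F_T)\to H^0_x(R^1f_*F^\sharp)\to H^1(T_0,F^\sharp|_{T_0})$$
are injective. Their composite factors through $H^1(T_0,F_T|_{T_0})$.

If $x$ is not an lc center, then $T_0$ is empty and we are done. In general, the MMP that produces a dlt model from $T$ is an isomorphism at the generic points of the lc strata. So the strata $E$ of $T_0$ are crepant birational to strata of a dlt model, and Lemma 4.6 applies to them. Since $F_T|_E=F_E$, the Mayer–Vietoris resolution gives $H^1(T_0,F_T|_{T_0})=0$. ∎

To pass to slc pairs we also need an extension result.

**Proposition 4.8.** *Let $(X,\Delta)$ be an affine $\mathcal S$-pair with $rN_X=\operatorname{div}\phi$, and let $Y\to X$ be the normalized cyclic cover. For $k<\dim X$, let $W_k$ be the union of the lc centers of dimension $\le k$. Let $t$ be a regular eigenfunction on the reduced preimage of a dense open subset of $W_k\setminus W_{k-1}$. Assume that, in the Euclidean topology, $t$ is bounded near every point of $Y$ and tends to $0$ at the points over $W_{k-1}$. Then $t$ extends to a regular eigenfunction on $Y$ that vanishes over $W_{k-1}$.*

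*Proof.* We first show that $t$ extends continuously to the reduced preimage $Y_{W_k}$, with value 0 over $W_{k-1}$. Let $z\in W_k\setminus W_{k-1}$. By (4.1.3), $z$ lies on a unique $k$-dimensional lc center $V$, and $V$ is normal at $z$. So the bounded rational function $t^r$ on $V$ is regular at $z$.

Suppose that $z$ is on no gap component. Near $z$, the cover ramifies only along components with coefficient of the form $1-\frac1c$, and with index dividing $c$. So the crepant boundary on $Y$ is effective there, and $Y$ is an lc pair. Its lc centers are the components of the preimages of those of $X$ [KM98, 5.20]. By (4.1.3), $Y_V$ is normal over $z$, and $t$ is regular there.

Suppose that $z$ is on a gap component and that $t\not\equiv0$ over $V$. Take $E\to V$ and a gap divisor $P$, with coefficient $a$, from Lemma 4.5. At the generic point of $V$, the function $t$ comes from a generator of $\mathcal O_X(N_X)$. The residue of this generator is a rational $m$-canonical form $\eta$ on $E$, and
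$$\tfrac1r\operatorname{ord}_P(t^r)=\operatorname{ord}_P\eta+ma\notin\mathbb Z .$$
So $t^r$ is not a unit at $z$, and $t$ tends to $0$ over $z$. This proves continuity.

Points over $\operatorname{Supp}\Theta$ have nontrivial stabilizer, so every continuous eigenfunction vanishes there. We can therefore extend $t$ by zero to the preimage of $W=W_k\cup\operatorname{Supp}\Theta$.

Choose a dlt model and a reduced divisor $D\le\lfloor\Delta_{X^d}\rfloor$ with image $W_k$. Take $X'$ as in Lemma 4.4(b) and a log resolution $f':T\to X'$, and put $f=\pi f'$. Since $\pi^{-1}(W)=\operatorname{Supp}\Gamma'$, the sheaf of eigenfunctions on $T_Y$ that vanish over $W$ is
$$L=\mathcal O_T\bigl(\lfloor f'^*(N_{X'}-\epsilon\Gamma')\rfloor\bigr).$$
We have $\{N_{X'}-\epsilon\Gamma'\}=(1-\epsilon)\Gamma'\le(1-\epsilon)\Delta'^+$, which is klt in codimension 2 by Lemma 4.2(3). So $R^1f'_*L=0$ by Lemma 4.3(2). Hence
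$$R^1f_*L=R^1\pi_*\mathcal O_{X'}(\lfloor N_{X'}\rfloor-D'),$$
and this sheaf has no associated point in $W$.

It follows that $f_*F_T\to f_*(F_T/L)$ is surjective. The pull-back of $t$ is a continuous rational function on the reduced preimage of $W$ in $T_Y$, which is seminormal by (2.2). So it is a section of $F_T/L$, and it lifts to a section of $f_*F_T=F_X$. ∎

## 5. Rounded pluricanonical sheaves on slc pairs

*Proof of Theorem 1.4.*

**Step 1: reductions.** As in Case II of Section 3, we may perturb the irrational coefficients to rational ones. This changes neither the sheaf, nor the lc centers, nor the hypotheses.

Choose functions that give a transcendence basis of the residue field of $x$, and pass to the geometric generic fiber of the map they define. By the Lefschetz principle, we may then assume that $x$ is a closed point of a complex pair of dimension $n\ge3$.

We may also assume that $D=0$. To see this, glue two copies of $X$ along $D$, as in [KK23, Prop. 5.1], and let $\rho$ be the projection to $X$. With boundary $\rho^*(\Delta-D)$, the result is an slc pair that satisfies the hypotheses. Its rounded $m$-canonical sheaf pushes forward to
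$$\omega_X^{[m]}(\lfloor m\Delta\rfloor)\oplus\omega_X^{[m]}(\lfloor m\Delta\rfloor-D).$$

**Step 2: the normalization.** Shrink $X$ so that it is affine, no closed point other than $x$ is an lc center, and $N=m(K_X+\Delta)$ satisfies $rN=\operatorname{div}\phi$. Here $K_X$ is chosen to be a Mumford divisor. Put $F=\mathcal O_X(\lfloor N\rfloor)$ and
$$Y=\operatorname{Spec}_X\bigoplus_{j=0}^{r-1}\mathcal O_X(\lfloor jN\rfloor)\,\phi^{j/r}.$$
This cover is demi-normal.

Let $\bar X$ be the normalization of $X$, and $C$ the normalization of its conductor. Both are (possibly disconnected) $\mathcal S$-pairs. Let $\bar Y$ and $C_Y$ be their normalized covers. Write $p:C_Y\to\bar Y$ for the natural map and $\tau$ for the gluing involution. The map $\delta=p^*-\tau^*p^*$ gives an exact sequence of sheaves on $X$,
$$0\to F\to F_{\bar X}\xrightarrow{\ \delta\ }Q\to0,\qquad Q\subset F_C .$$

Since $Y$ is $S_2$, it is analytically locally connected in codimension 1. So any two points in a fiber of $\bar Y\to Y$ are joined by a chain of relations $p(c)\sim p(\tau c)$, of bounded length. The same holds for $\bar X\to X$.

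By (4.1.4), the dimension of the minimal stratum through a point is preserved by $C\to\bar X$. It is also preserved by $\tau$. Hence, for $k\le n-1$, there are closed subsets $W_k\subset X$ whose preimages in $\bar X$ and in $C$ are the unions of the strata of dimension $\le k$.

If $x$ is an lc center, then by (4.1.4) all points over $x$ in $\bar X$ and $C$ have the same source. By the hypothesis and Lemma 4.5, this source has a gap divisor.

In either case, Proposition 4.7 gives $H^2_x(F_{\bar X})=0$. Since $C$ is normal of dimension $\ge2$, we have $H^1_x(Q)=H^0_x(F_C/Q)$. It remains to show that this group is zero.

**Step 3: averaging along the strata.** Let $\sigma$ be a section of $F_C$ whose class modulo $Q$ is supported at $x$. Then $\sigma=\delta(u)$ for a rational section $u$ of $F_{\bar X}$ that is regular at the generic point of every positive-dimensional stratum. We modify $\sigma$ by sections of $Q$, and $u$ accordingly, so that $\sigma$ vanishes over $W_k$ for $k=0,\dots,n-1$.

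For $k=0$ no modification is needed. Indeed, if $x$ is an lc center and $\sigma$ is nonzero at a point over $x$, then $N_C$ is Cartier at the corresponding point of $C$. The source of that point would then have no gap divisor.

Suppose that $\sigma$ vanishes over $W_{k-1}$. Over a suitable dense open subset of $W_k\setminus W_{k-1}$, define
$$t(y)=\frac1{|\Phi_y|}\sum_{y'\in\Phi_y}\bigl(u(y)-u(y')\bigr),$$
where $\Phi_y$ is the fiber of $\bar Y\to Y$ through $y$. Then $t$ is a regular eigenfunction, and $\delta t=\sigma$ over this open set.

Each difference $u(y)-u(y')$ is a sum of boundedly many values of $\sigma$, taken at points with the same image in $X$ as $y$. All the maps to $X$ are finite. So $t$ is locally bounded, and it tends to $0$ over $W_{k-1}$.

By Proposition 4.8, $t$ extends to a section $\bar t$ of $F_{\bar X}$ that vanishes over $W_{k-1}$. The preimage of $W_k\setminus W_{k-1}$ in $C_Y$ has pure dimension $k$. Hence $\sigma-\delta\bar t$ vanishes over $W_k$.

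All of $C$ lies over $W_{n-1}$, so the original $\sigma$ is a section of $Q$. Thus $H^2_x(F)=0$. Since $F$ is $S_2$, its depth at $x$ is at least 3. ∎

*Proof of (1.3.1).* By (1.7.1) we may assume that $B$ is the spectrum of a finite local $\mathbb C$-algebra. By Theorem 1.2, $X$ is flat with slc fiber $X_0$, and $F_m+\sum\{ma_i\}D_i$ is $\mathbb R$-Cartier.

Let $Z'$ be the intersection of $Z$ with the union of those $D_i$ for which $\{ma_i\}>a_i$. These $a_i$ satisfy $\frac56<a_i<1$ and $ma_i\notin\mathbb Z$. By (1.2.8), $F_m$ is flat with $S_2$ fiber on $X\setminus Z'$.

The coefficients of $\Delta_0$ are in $\mathcal S$, since components can coincide only as $\frac12+\frac12$. For the same reason,
$$(F_m)_0=\omega_{X_0}^{[m]}(\lfloor m\Delta_0\rfloor-D)\quad\text{for some }0\le D\le\lfloor\Delta_0\rfloor .$$
By Theorem 1.4 this sheaf has depth $\ge3$ along $Z'$. So its restriction to $X\setminus Z'$ has $R^1j'_*=0$, where $j':X\setminus Z'\hookrightarrow X$.

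On $X\setminus Z'$, the kernel of $F_m\to(F_m)_0$ is a successive extension of copies of $(F_m)_0$. Applying $j'_*$ shows that $F_m\to(F_m)_0$ is surjective. ∎

## 6. Examples

**Construction 6.1.** Fix coprime positive integers $p,q$, and $k\ge1$. Let $\mathbb G_m$ act on $\mathbb A^{k+3}$, with coordinates $x_1,x_2,z,y_1,\dots,y_k$, by the weights
$$p,\quad q,\quad-(p+q),\quad-1,\dots,-1 .$$
Let $X_0$ be the affine quotient; it has dimension $k+2$. The action is free on
$$V^\circ=\{(x_1,x_2)\ne0,\ (z,y)\ne0\},$$
and $U_0=V^\circ/\mathbb G_m$ is the complement of a single point $Z$ in $X_0$.

Deform $V^\circ$ over $A=\mathbb C[\varepsilon]/(\varepsilon^2)$ by gluing the charts $x_1\ne0$ and $x_2\ne0$ along
$$z\mapsto z+\frac{\varepsilon}{x_1x_2}.$$
The gluing is equivariant, so the quotient $U$ is a smooth deformation of $U_0$. Let $\mathcal O_U(d)$ be the line bundle of functions of weight $d$. The gluing preserves the volume form, so $\omega_{U/A}\simeq\mathcal O_U(k)$.

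A polynomial $h$ of weight $d$ lifts to a section of $\mathcal O_U(d)$ exactly when the Čech cocycle $\partial_zh/(x_1x_2)$ is a coboundary, that is, when $\partial_zh\in(x_1,x_2)$. This is automatic if $d>-(p+q)$, because $\partial_zh$ then has positive weight. If $d\le-(p+q)$, it fails for $h=zy_1^{-d-p-q}$.

In particular, $X=\operatorname{Spec}H^0(U,\mathcal O_U)$ is a flat deformation of $X_0$, and
$$j_*\mathcal O_U(d)\text{ is flat over }A\iff d>-(p+q).\tag{6.1.1}$$

Let $h_1(x_1,x_2)$ be a reduced polynomial of weight $w$ that is not divisible by $x_1$. For $\ell\ge2$ put
$$e=\ell(p+q)-p,\qquad h_2=x_1z^\ell+y_1^e+\dots+y_k^e .$$
Then $h_2$ has weight $-e$. Both polynomials lift, and the lifts define relative Mumford divisors $D_1,D_2$ that are Cartier on $U$. Let $a,b\in(0,1)$ satisfy
$$be=k+aw\qquad\text{and}\qquad aw\le p+q-\frac p\ell .\tag{6.1.2}$$
The equality says that $K_{X/A}+aD_1+bD_2\sim_{\mathbb R}0$.

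We claim that the closed fiber is lc. The quotient of $\{(x_1,x_2)\ne0\}$ is a small projective modification of $X_0$, so it suffices to check the claim on this open subset of $\mathbb A^{k+3}$. By the Thom–Sebastiani formula [Kol97, 8.21], the log canonical threshold of $h_2$ is at least $\min\{1,\frac1\ell+\frac ke\}$. This is at least $b$, by (6.1.2). On our open set, $(h_1=0)$ is smooth and lies in $\{x_1\ne0\}$. There we can use $x_1^{1/\ell}z$ as an étale coordinate, and then $h_1,h_2$ depend on disjoint sets of variables. This proves the claim. The fiber is klt if the inequality in (6.1.2) is strict.

Thus $(X,aD_1+bD_2)$ satisfies (1.2.1–5).

*Proof of (1.3.2).* If $a\in\{\frac13,\frac14,\frac15,\frac25,\frac35\}$, take $(p,q)=(1,1)$ and $h_1=x_1^3+x_2^3$, so that $w=3$. Otherwise take $(p,q)=(2,3)$ and $h_1=x_1^3+x_2^2$, so that $w=6$. In both cases $\gamma:=p+q-aw$ is positive.

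By Dirichlet's theorem, choose $\ell\gg0$ such that $e$ is prime. Put $k=e-p-q$. Then (6.1.2) holds with $b=1-\gamma/e\in(\frac56,1)$.

We have $F_m|_U=\mathcal O_U(d)$, where $d$ is the integer $e\{mb\}-w\{ma\}$. By (6.1.1), it is enough to find $m$ with
$$w\{ma\}\ge p+q\qquad\text{and}\qquad e\{mb\}<1 .$$

Suppose that $a$ is rational with denominator $c$. Then $c\ge3$ in the first case and $c\ge6$ in the second. The first inequality holds whenever $\{ma\}=1-\frac1c$, which fixes $m$ modulo $c$. The number $e\{mb\}$ is the residue of $-m\gamma$ modulo $e$. The integer $c\gamma$ is prime to $e$, so we can change $m$ by a multiple of $c$ to bring this residue into $[0,1)$.

Suppose that $a$ is irrational. Take $m=em'$, so that $\{mb\}=\{6m'a\}$. Choose $i\in\{1,5\}$ with $ei\equiv5\pmod 6$, and choose $m'$ such that $\{m'a\}$ is slightly larger than $\frac i6$. Then both inequalities hold. ∎

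**Example 6.2 (Flatness of the $D_i$ is not automatic).** In Construction 6.1 take $p=q=1$ and $h_1=x_1^2+x_2^2$. Then $D_1$ is a relative Cartier divisor on $U$. Its ideal sheaf $j_*\mathcal O_U(-2)$ is not flat, by (6.1.1). So $D_1$ is not flat.

The choice $k=1$, $\ell=2$ gives a family of threefold pairs
$$\bigl(X,\tfrac34D_1+\tfrac56D_2\bigr)$$
that satisfies all the hypotheses of [KK23, Thm. 1.2]. This answers the question in [KK23, 1.3.7].

Every standard coefficient $a=1-\frac1c<1$ occurs in this way, with $b$ standard as well. Take $\ell\gg0$, so that $e=2\ell-1$. If $c$ is even, then $k=e-2$ gives $1-b=\frac2{ce}$. If $c$ is odd, choose $e$ divisible by $c+2$; then $k=e-3$ gives $1-b=\frac{c+2}{ce}$.

**Example 6.3 (A Du Bois hull does not imply flatness).** We use the classical deformation of a cone by hyperplane sections. Let $V=\mathbb P^2\times E$, with $E$ an elliptic curve. Let $M$ be very ample on $V$, and let $S\in|M|$ be a smooth surface with equation $t$.

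In the punctured affine cone over $(V,M)$, the subscheme $U=(t^2=0)$ is flat over $\mathbb C[t]/(t^2)$. Put $X=\operatorname{Spec}H^0(U,\mathcal O_U)$. It has dimension 3, and depth $\ge2$ at the vertex.

We have $H^i(V,M^j)=0$ for $i,j>0$, and $H^i(V,\mathcal O_V)=0$ for $i\ge2$. Hence $H^i(S,M^j)=0$ for $i,j>0$. So the $S_2$-hull of the closed fiber, which is the cone over $(S,M|_S)$, is Du Bois [GK14, 2.5].

The obstruction to lifting a function of degree 1 from this cone to $U$ is the composite
$$H^0(S,M)\twoheadrightarrow H^1(V,\mathcal O_V)\simeq H^1(S,\mathcal O_S)\ne0 .$$
So $X$ is not flat. This answers the question that follows [KK23, Thm. 1.6].

## References

[BCHM10] C. Birkar, P. Cascini, C. D. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BdJ14] B. Bhatt, A. J. de Jong, *Lefschetz for local Picard groups*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

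[Bir12] C. Birkar, *Existence of log canonical flips and a special LMMP*, Publ. Math. IHÉS 115 (2012).

[EV92] H. Esnault, E. Viehweg, *Lectures on vanishing theorems*, Birkhäuser, 1992.

[Fuj11] O. Fujino, *Fundamental theorems for the log minimal model program*, Publ. RIMS 47 (2011).

[GK14] P. Graf, S. J. Kovács, *Potentially Du Bois spaces*, J. Singul. 8 (2014).

[KK20] J. Kollár, S. J. Kovács, *Deformations of log canonical and F-pure singularities*, Algebr. Geom. 7 (2020).

[KK23] J. Kollár, S. J. Kovács, *KSB stability is automatic in codimension ≥ 3*, arXiv:2304.09009.

[KM98] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.

[Kol97] J. Kollár, *Singularities of pairs*, Proc. Sympos. Pure Math. 62 (1997).

[Kol11a] J. Kollár, *Seminormal log centers and deformations of pairs*, arXiv:1103.0528.

[Kol11b] J. Kollár, *Sources of log canonical centers*, arXiv:1107.2863.

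[Kol13a] J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press, 2013.

[Kol13b] J. Kollár, *Grothendieck–Lefschetz type theorems for the local Picard group*, J. Ramanujan Math. Soc. 28A (2013).

[Kol18] J. Kollár, *Log-plurigenera in stable families*, arXiv:1801.05414.

[Kol19] J. Kollár, *Families of divisors*, arXiv:1910.00937.

[Kol23] J. Kollár, *Families of varieties of general type*, Cambridge Univ. Press, 2023.

[MSS17] L. Ma, K. Schwede, K. Shimomoto, *Local cohomology of Du Bois singularities and applications to deformations in families*, Compos. Math. 153 (2017).
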